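\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\kk}{\Bbbk}
\newcommand{\MM}{\mathscr{M}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
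\newcommand{\rk}{\operatorname{rk}}

\title[The optimal slope of homological stability]{The optimal slope of homological stability for moduli spaces of high dimensional manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that moduli spaces of simply-connected manifolds of dimension $2n\geq 6$ satisfy homological stability of slope $2/3$ under connected sum with $S^n\times S^n$, improving the slope $1/2$ of Galatius and Randal-Williams. In every such dimension our linear range is the best possible. After inverting $2$ we obtain slope $1$.
\end{abstract}
\maketitle

\section{Introduction and statement of results}

Harer \cite{Har} proved that the homology of the mapping class group of a surface is independent of the genus in a range of degrees, and the slope of this range was eventually raised to $2/3$ \cite{Bol}. Galatius and Randal-Williams \cite{GRW} proved the corresponding theorem for simply-connected manifolds of even dimension at least six, with slope $1/2$. In this paper we determine the best linear range in which their theorem holds.

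\begin{definition}
Let $W$ be a compact smooth $2n$-manifold with non-empty boundary. Its \emph{moduli space} is $\MM(W)=B\mathrm{Diff}_\partial(W)$. Write $W_g=\#^g(S^n\times S^n)$ and $W_{g,1}=D^{2n}\#W_g$. The \emph{genus} $g(W)$ is the largest $g$ such that $W_{g,1}$ embeds in $W$.
\end{definition}

Gluing on the cobordism $([0,1]\times\partial W)\#W_1$, with the sum formed in any chosen component, gives a stabilisation map $s\colon\MM(W)\to\MM(W\#W_1)$. For $W$ simply-connected of genus $g$ and $2n\geq6$, \cite[Theorem 1.2]{GRW} says that $H_k(s)$ is onto for $2k\leq g-1$ and bijective for $2k\leq g-3$.

\begin{theorem}\label{thm:main}
Let $W$ be simply-connected, of dimension $2n\geq6$ and genus $g$. The map
\[ s_*\colon H_k(\MM(W))\longrightarrow H_k(\MM(W\#W_1)) \]
is
\begin{enumerate}[(i)]
\item an epimorphism for $3k\leq 2g-1$ and an isomorphism for $3k\leq 2g-4$, with $\Z$-coefficients;
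\item an epimorphism for $3k\leq 2g+1$ and an isomorphism for $3k\leq 2g-2$, with $\Z$-coefficients, if $n=3$ or $7$;
\item an epimorphism for $k\leq g$ and an isomorphism for $k\leq g-1$, with $\Z[\frac12]$-coefficients.
\end{enumerate}
\end{theorem}

Equivalently, the relative homology of $s$ vanishes throughout the epimorphism range. Neither the slope nor the constant term of the integral ranges can be improved.

\begin{theorem}\label{thm:sharp}
For $2n\geq6$ the group $H_k(\MM(W_{g+1,1}),\MM(W_{g,1});\Z)$ is non-zero if
\begin{enumerate}[(i)]
\item $n\neq3,7$, $g\equiv1,2,3,4,6$ or $11 \pmod{12}$, and $k=\lceil 2g/3\rceil$; or
\item $n=3,7$, $g\equiv2\pmod 3$, and $k=(2g+2)/3$.
\end{enumerate}
\end{theorem}

We do not know whether Theorem \ref{thm:main}(iii) is optimal, and we do not treat the tangential structures or local coefficients of \cite[Theorem 1.4]{GRW}.

\subsection{Stable homology and arithmetic groups}

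The stable cohomology of $\MM(W_{g,1})$ was calculated in \cite{GRWs}, so Theorem \ref{thm:main}(iii) doubles the range of \cite[Corollary 1.8]{GRW}.

\begin{corollary}
For $2n\geq6$, the ring $H^*(\MM(W_{g,1});\Q)$ agrees in degrees $*\leq g-1$ with the polynomial ring on the classes $\kappa_c$, where $c$ runs over the monomials of degree greater than $2n$ in $e,p_{n-1},\dots,p_{\lceil (n+1)/4\rceil}$.
\end{corollary}

The proof also applies to the groups through which diffeomorphisms act on $H_n(W_{g,1})$.

\begin{theorem}\label{thm:groups}
Let $G_g$ be $\mathrm{O}_{g,g}(\Z)$, $\Sp_{2g}(\Z)$, or the theta subgroup of $\Sp_{2g}(\Z)$. The conclusions of Theorems \ref{thm:main} and \ref{thm:sharp} hold for $BG_g\to BG_{g+1}$, with $\Sp_{2g}(\Z)$ in the role of $n=3,7$ and the other two groups in the role of $n\neq 3,7$.
\end{theorem}

\subsection{Earlier work}

The closest result is due to Sierra \cite{Sie}, and concerns $W=W_{g,1}$ with $n$ odd. For these manifolds he proved Theorem \ref{thm:main}(ii), slope $2/3$ over $\Z[\frac12]$, and slope $\frac{3n-6}{3n-5}$ over $\Q$, and he conjectured rational slope at least $1$. For odd $n\neq3,7$ he showed that the integral slope is either exactly $1/2$ or at least $2/3$. Theorem \ref{thm:main} proves the conjecture and decides the alternative. For even $n$, or for general $W$, we know of no earlier improvement on slope $1/2$. Slope $2/3$ for $\Sp_{2g}(\Z)$ is due to Sierra and Wahl \cite{SW}.

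Like Sierra, we follow the approach through $E_k$-algebras and splitting complexes of Galatius, Kupers and Randal-Williams \cite{cells,E2}. We use it in the form of the stability Hopf algebra of Randal-Williams \cite{RW}. The idea of proving optimality by mapping this Hopf algebra onto the dual of $A(1)$ is due to Wang \cite{Wang}, who used it for $\GL_n(\F_2)$, $\GL_n(\Z)$ and $\mathrm{Aut}(F_n)$. Our argument away from $2$ is modelled on that of Kupers, Miller and Patzt \cite{KMP} for $\GL_n(\Z)$; see also \cite{BMS}. The main new ingredients are a connectivity theorem for splittings of an arbitrary simply-connected manifold (Theorem \ref{thm:top}) and the calculations in Theorem \ref{thm:hopf}.

\section{Techniques}

A space is \emph{$m$-acyclic} if its reduced integral homology vanishes in degrees $\leq m$. Thus $(-1)$-acyclic means non-empty, and every space is $(-2)$-acyclic. For $a,b\geq-2$, the join of an $a$-acyclic and a $b$-acyclic complex is $(a+b+2)$-acyclic, and its next homology group is $\widetilde H_{a+1}\otimes\widetilde H_{b+1}$. Homology groups written without coefficients have coefficients in a field $\kk$.

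\subsection{Posets}

We identify a poset with its realisation. The first lemma is immediate from the Mayer--Vietoris spectral sequence.

\begin{lemma}\label{lem:nerve}
Let a complex $Y$ be the union of a non-empty family of subcomplexes. If for all $p\geq0$ every intersection of $p+1$ members is $(m-p)$-acyclic, then $Y$ is $m$-acyclic.
\end{lemma}

The second is a form of Quillen's fibre theorem \cite{Qui}.

\begin{lemma}\label{lem:fibre}
Let $f\colon X\to Y$ be a map of posets with $Y$ finite-dimensional, and suppose that every \emph{link}
\[ \mathrm{Lk}(y)=f^{-1}(Y_{\leq y})*Y_{>y} \]
is $(m-1)$-acyclic. Then $H_i(Y,X;\Z)=0$ for $i\leq m$. If moreover $f$ is $G$-equivariant and the coinvariants $\widetilde H_m(\mathrm{Lk}(y))_{G_y}$ vanish for all $y$, then $H_{m+1}(Y,X)_G=0$.
\end{lemma}

\begin{proof}
Model the mapping cylinder by the poset $X\sqcup Y$, in which $x<y$ if $f(x)\leq y$. Build it from $X$ by adding the elements of $Y$ in order of decreasing height. Adding $y$ cones off $\mathrm{Lk}(y)$. This gives the vanishing. It also gives a finite $G$-invariant filtration of $H_{m+1}(Y,X)$ whose graded pieces are quotients of the sums $\bigoplus_y\widetilde H_m(\mathrm{Lk}(y))$ over the elements of a given height.
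\end{proof}

\subsection{Subspaces spanned by a set}

For a spanning subset $E\subset\Q^r$, $r\geq 1$, let $\cT(E)$ be the poset of proper non-zero subspaces spanned by elements of $E$. The following is the theorem of Folkman on geometric lattices (see \cite{Fol,Bjo}); infinite $E$ are covered by taking a direct limit.

\begin{lemma}\label{lem:folkman}
The poset $\cT(E)$ is $(r-3)$-acyclic, and $\widetilde H_{r-2}(\cT(E))$ is spanned by the apartment classes $[x_1,\dots,x_r]$ of bases contained in $E$. These are alternating and satisfy $\sum_i(-1)^i[x_0,\dots,\widehat{x_i},\dots,x_r]=0$, where dependent tuples are read as zero.
\end{lemma}

\begin{lemma}\label{lem:steinberg}
Let $r\geq2$ and $\operatorname{char}\kk\neq2$. Let $E$ be $\Z^r$ or $\{1\}\times\Z^{r-1}$, and let $G\leq\GL_r(\Z)$ be the group preserving $E$. Then $\widetilde H_{r-2}(\cT(E))_G=0$.
\end{lemma}

\begin{proof}
This is known (cf.\ \cite{KMP}); we use the argument of \cite{AR}. If a basis $x_1,\dots,x_r\in E$ does not generate $\Z^r$, there is a non-zero $y=\sum t_ix_i\in\Z^r$ with $0\leq t_i<1$. For the second choice of $E$, the sum $t=\sum t_i$ is a positive integer smaller than the number of non-zero $t_i$, and we subtract $1$ from $t-1$ of these. In both cases we get $y\in E$ with all $|t_i|<1$. The relation then writes $[x_1,\dots,x_r]$ in terms of apartments with smaller $|\det|$. So the apartments of $\Z$-bases span. Each is negated by the element of $G$ transposing $x_1$ and $x_2$.
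\end{proof}

\subsection{Stability Hopf algebras}

Our chain complexes have a degree $d\geq0$ and an additional \emph{weight} $g\geq0$. We write $H_{g,d}$ for their homology, and all tensor products are derived. Let $R$ be a differential graded algebra with $H_{*,0}(R)=\kk[\sigma]$, where $\sigma$ has weight $1$. For a left module $N$, let $N/\sigma=(R/\sigma)\otimes_RN$ be the cone of multiplication by $\sigma$. Filter the right module $R/\sigma$ by weight and then by Postnikov sections. This shows that $H_{g,d}(N/\sigma)$ is assembled from subquotients of the groups
\begin{equation}\label{eq:cells}
H_{g-a,d-b}(R/\sigma)\otimes H_{a,b}(\kk\otimes_RN).
\end{equation}
The same is true over $\Z$, with additional torsion products one degree higher. We say that $N$ has a \emph{cell} in bidegree $(a,b)$ if $H_{a,b}(\kk\otimes_RN)\neq0$.

Suppose that the multiplication extends to an $E_2$-structure. Then $\Tor^R=H_{*,*}(\kk\otimes_R\kk)$ is a connected Hopf algebra. Call $R$ \emph{standard} if $\Tor^R_{g,d}=0$ for $d<g$. In that case the diagonal
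\[ \Delta=\Delta(R)=\bigoplus_g\Tor^R_{g,g} \]
is a quotient Hopf algebra, the \emph{stability Hopf algebra} of \cite{RW}. The whole of $\Tor^R_{*,1}$ is spanned by the suspension $\bar\sigma$ of $\sigma$. As $\sigma^2\neq0$, the reduced coproduct vanishes on $\Delta_2$, so the exterior algebra $\sE$ on $\bar\sigma$ is a quotient Hopf algebra of $\Delta$.

For a quotient $C$ of $\Delta$, let $\Omega C$ be its cobar construction. When $C$ has finite type we have $H_{g,d}(\Omega C)=\Ext_{C^\vee}^{g-d,g}(\kk,\kk)$. The next proposition is a version of the comparison principle of \cite{RW}, and we include a proof.

\begin{proposition}\label{prop:compare}
Let $R$ be standard, and let $\Delta\to C$ be a surjection of Hopf algebras which is bijective in weights $<j$, where $2\leq j\leq\infty$. Put $\ell(g,d)=d-(1-\frac1j)g$.
\begin{enumerate}[(i)]
\item After replacing $R$ by an equivalent algebra, there is an algebra map $R\to\Omega C$ sending $\sigma$ to $[\bar\sigma]$. Every cell $(a,b)$ of its cofibre has $b\geq2$, and either $b>a$ or $a=b\geq j$.
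\item Suppose $H_{g,d}(\Omega C/\sigma)=0$ for $\ell(g,d)<c$. Then $H_{g,d}(R/\sigma)=0$ for $\ell(g,d)<c$, and $H_{g,d}(R/\sigma)\to H_{g,d}(\Omega C/\sigma)$ is onto for $\ell(g,d)<c+1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Replace $R$ by its minimal model. This is a tensor algebra $TV$ with $\kk\oplus\Sigma V=\Tor^R$, whose differential is decomposable and has the coproduct as its quadratic part. All generators have $g-d\leq1$; call those with $g-d=1$ diagonal. A word in diagonal generators has length $g-d$. So such a word can occur only in the differential of a diagonal generator, and then it has length two. Sending the other generators to zero therefore defines a map $TV\to\Omega\Delta$, which we compose with $\Omega\Delta\to\Omega C$.

The two-term resolution of $\kk$ over $TV$ identifies $\kk\otimes_R\Omega C$ with $\Tor^R\otimes\Omega C$. The differential increases word length in $\Omega C$, and the part which increases it by one is the cobar differential of the $C$-comodule $\Tor^R$. As $\Tor^R\to C$ is a surjection of connected Hopf algebras, \cite[Theorem 4.7]{MM} gives an isomorphism of comodules $\Tor^R\cong K\otimes C$, with $K=\Tor^R\,\square_C\,\kk$. The word-length filtration is finite in each weight, so $H_{*,*}(\kk\otimes_R\Omega C)\cong K\subset\Tor^R$. The diagonal part of $K$ vanishes in weights $0<a<j$. This proves (i).

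For (ii), let $N$ be the cofibre. Its cells have $\ell(a,b)\geq1$. If $\ell(g,d)<c$, then $H_{g,d}(R/\sigma)$ is a quotient of $H_{g,d+1}(N/\sigma)$. By \eqref{eq:cells} this is assembled from groups $H_{g-a,d+1-b}(R/\sigma)$, which have $\ell<c$ and degree less than $d$. They vanish by induction on $d$. Now \eqref{eq:cells} gives $H_{g,d}(N/\sigma)=0$ for $\ell(g,d)<c+1$, and hence the surjectivity.
\end{proof}

We shall use $\sE$ and the duals $A(1)_*$, $E(1)_*$ of two subalgebras of the mod $2$ Steenrod algebra. The algebra $A(1)$ is generated by $Sq^1$ and $Sq^2$ subject to $Sq^1Sq^1=0$ and $Sq^2Sq^2=Sq^1Sq^2Sq^1$. Its primitives are spanned by $Sq^1$ and $[Sq^1,Sq^2]$, which generate the exterior algebra $E(1)$. We have \cite[\S3.1]{Rav}
\[
\Ext_{E(1)}=\F_2[h_0,v],\qquad
\Ext_{A(1)}=\F_2[h_0,h_1,\alpha,\beta]/(h_0h_1,\,h_1^3,\,h_1\alpha,\,\alpha^2-h_0^2\beta),
\]
where $h_0=[\bar\sigma]$ and $v,h_1,\alpha,\beta$ have $(g,d)=(3,2),(2,1),(7,4),(12,8)$. Taking the kernel and cokernel of $h_0$, we find that $H_{*,*}(\Omega C/\sigma)$ is non-zero in exactly the following bidegrees, where $i\geq0$.
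\begin{equation}\label{eq:table}
\begin{array}{ll}
C=\sE: & (0,0),\\
C=E(1)_*: & (3i,2i),\\
C=A(1)_*: & (12i,8i)+\{(0,0),(2,1),(3,2),(4,2),(5,3),(7,4)\}.
\end{array}
\end{equation}

\section{Algebra}

We use quadratic modules $(M,\lambda,\mu)$ over $\Z$ as in \cite[\S3]{GRW}. Thus $\lambda$ is an $\epsilon$-symmetric form, $\mu\colon M\to\Z/\Lambda$ is a quadratic refinement, and the form parameter $(\epsilon,\Lambda)$ is $(1,0)$, $(-1,2\Z)$ or $(-1,\Z)$. In this section we also allow their mod $2$ analogues: quadratic forms and alternating forms over $\F_2$. Modules are finitely generated and may be degenerate.

Let $\sH$ be the hyperbolic plane, with basis $e,f$. A module isomorphic to $\sH^r$ is \emph{hyperbolic of genus $r$}, and the \emph{Witt index} $g(M)$ is the largest genus of a hyperbolic submodule. Put $G_g=\mathrm{Aut}(\sH^g)$. Over $\Z$ these are the groups of Theorem \ref{thm:groups}, and over $\F_2$ they are $\mathrm{O}^+_{2g}(\F_2)$ and $\Sp_{2g}(\F_2)$.

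A submodule is \emph{isotropic} if $\lambda$ and $\mu$ vanish on it. A \emph{Lagrangian} of $\sH^r$ is an isotropic summand of rank $r$. If $l_1,\dots,l_r$ span an isotropic submodule and $\lambda(l_i,m_j)=\delta_{ij}$, then adding suitable combinations of the $l_i$ to the $m_j$ produces a hyperbolic basis. We use this without further comment.

\begin{lemma}\label{lem:witt}
For a linear functional $\phi$ on $M$ we have $g(\ker\phi)\geq g(M)-1$. For a hyperbolic submodule $U\subset M$ we have $g(U^\perp)=g(M)-g(U)$.
\end{lemma}

\begin{proof}
Write $M=M_0\oplus\sH^g$ with $g=g(M)$. By \cite[Proposition 4.1]{GRW}, or its reduction mod $2$, an automorphism of $\sH^g$ moves any given vector into the first summand. Applying this to the vector dual to $\phi|_{\sH^g}$ gives the first claim, as in \cite[Corollary 4.2]{GRW}.

For the second it suffices to treat a plane $U=\langle e,f\rangle$. Apply the same fact to the component of $e$ in $\sH^g$. We find a copy of $\sH^{g-1}$ in $e^\perp=U^\perp\oplus\langle e\rangle$, and the projection $e^\perp\to U^\perp$ preserves $\lambda$ and $\mu$. So $g(U^\perp)\geq g-1$. The other inequality is clear.
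\end{proof}

Let $\cP(M)$ be the poset of non-zero hyperbolic submodules of $M$, and $\cP_{<g}(M)$ the subposet of those of genus less than $g$. For symplectic lattices the following goes back to van der Kallen and Looijenga \cite{vdKL}.

\begin{theorem}\label{thm:alg}
If $M$ is free and $g(M)\geq g$, then $\cP(M)$ is $(g-2)$-acyclic. The poset $\cP_{<g}(\sH^g)$ is $(g-3)$-acyclic.
\end{theorem}

\begin{proof}
We use induction on the rank, and may assume $g=g(M)\geq1$. If $M$ is hyperbolic then $\cP(M)$ has a greatest element. Otherwise, consider the non-zero functionals $\phi$ with $g(\ker\phi)\geq g$. By Lemma \ref{lem:witt}, every $U\in\cP(M)$ lies in a hyperbolic submodule of genus $g$, which is a proper summand of $M$. So the subcomplexes $\cP(\ker\phi)$ cover $\cP(M)$. An intersection of $p+1$ of these kernels has smaller rank and Witt index at least $g-p$. Its poset is thus $(g-p-2)$-acyclic, and Lemma \ref{lem:nerve} applies.

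Similarly, $\cP_{<g}(\sH^g)$ is covered by the $\cP(\ker\phi)$ for all $\phi\neq0$, and now $p+1$ kernels meet in a module of Witt index at least $g-p-1$.
\end{proof}

Put $\St_g=\widetilde H_{g-2}(\cP_{<g}(\sH^g))$. Orthogonal sum makes $\cR^a=\coprod_gBG_g$ an $E_\infty$-algebra; let $R^a$ be its chains. The weight $g$ part of the bar construction $B(\cR^a_{>0},\cR^a,\cR^a_{>0})$ is the Borel construction of $G_g$ acting on $\cP_{<g}(\sH^g)$. As in \cite[\S17]{cells}, this gives $\Tor^{R^a}_{g,d}=H_{d-g}(G_g;\St_g)$ for $g\geq1$. So $R^a$ is standard, and
\begin{equation}\label{eq:delta}
\Delta(R^a)_g=(\St_g)_{G_g}.
\end{equation}
These vector spaces are finite-dimensional, because the homology of each $G_g$ has finite type.

\begin{theorem}\label{thm:hopf}
Let $\Delta=\Delta(R^a)$, for one of the three form parameters over $\Z$.
\begin{enumerate}[(i)]
\item If $\operatorname{char}\kk\neq2$ then $\Delta=\sE$.
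\item If $\kk=\F_2$ and $\Lambda\neq\Z$, there is a surjection of Hopf algebras $\Delta\to A(1)_*$ which is bijective in weights $\leq2$.
\item If $\kk=\F_2$ and $\Lambda=\Z$, there is such a surjection $\Delta\to E(1)_*$.
\end{enumerate}
\end{theorem}

\section{Proof of Theorem \ref{thm:hopf}}

\subsection{Away from two}

Let $M=\sH^g$ over $\Z$, and let $T=T(M)$ be the poset of its non-zero isotropic summands.

\begin{lemma}\label{lem:T}
The poset $T$ is $(g-2)$-acyclic.
\end{lemma}

\begin{proof}
For the form parameters $(1,0)$ and $(-1,\Z)$ this is the Solomon--Tits theorem over $\Q$. For $(-1,2\Z)$, let $T_1$ be the poset of non-zero summands on which $\lambda$ vanishes. This is the symplectic building, so it is $(g-2)$-acyclic. Let $T_r\subset T_1$ consist of $T$ and all elements of rank $\geq r$, so that $T_{g+1}=T$. We show that $T_{r+1}\to T_r$ is injective on $\widetilde H_i(-;\Z)$ for $i\leq g-2$.

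We obtain $T_r$ from $T_{r+1}$ by coning off $T_{<V}*(T_1)_{>V}$ for each $V$ of rank $r$ with $\mu|_V\neq0$. The function $\mu|_V$ is linear; let $E\subset V^\vee$ be the set of its integral lifts. Taking annihilators identifies $T_{<V}$ with $\cT(E)^{op}$. The poset $(T_1)_{>V}$ is the building of $V^\perp/V$. So the join is $(g-3)$-acyclic, and it remains to prove that
\[ \widetilde H_{g-1}(T_r;\Z)\longrightarrow H_{g-1}(T_r,T_{r+1};\Z) \]
is onto. Gunnells \cite{Gun} proved that the top homology of the symplectic building is generated by the apartments of integral symplectic bases. So the target is generated by products of a class $[\phi_1,\dots,\phi_r]$, $\phi_i\in E$, with the apartment of a symplectic basis of $V^\perp/V$.

As $\mu|_V\neq0$, such a basis lifts to a hyperbolic basis of some $M'\subset V^\perp$. The complement $(M')^\perp\supset V$ has Arf invariant zero. Choose a symplectic basis $a_i,b_i$ for it such that the $a_i$ span $V$, with $\mu(a_1)=1$ and $\mu(a_i)=0$ for $i>1$. Adding $a_i$ to $b_i$ if necessary, we get $\mu(b_i)=0$ for $i>1$. The Arf invariant then forces $\mu(b_1)=0$. Identify $V^\vee$ with the span of the $b_i$, and let $v_i\in V\otimes\Q$ be the basis dual to the $\phi_i$.

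The $v_i$, the $\phi_i$ and the basis of $M'$ define a rational apartment in $T_1$. Its vertices are sums $A\oplus B\oplus C\subset V\oplus V^\vee\oplus M'$ with $\mu|_B=\mu|_C=0$. If $A\neq V$ then $A$ lies in some $\ker\phi_i$, so $\mu|_A=0$ too. Hence the apartment lies in $T_r$, and $V$ is its only vertex outside $T_{r+1}$. Its class maps to the given generator, up to sign.
\end{proof}

Call $(N,L)$ a \emph{pair of rank $h$} if $L\subset N$ are summands of $M$, $L$ is isotropic, and the image of $\lambda\colon L\to N^\vee$ is a summand of rank $h$. Put $L_0=L\cap N^\perp$ and $N_0=N\cap L^\perp$, so that $\lambda$ pairs $L/L_0$ perfectly with $N/N_0$. Define
\begin{align*}
\cQ(N,L)&=\{U\in\cP(N)\mid U\cap L\text{ is a Lagrangian of }U\},\\
\Gamma(N,L)&=\{\gamma\in G_g\mid(\gamma-1)M\subset N,\ (\gamma-1)L^\perp\subset L\}.
\end{align*}
The group $\Gamma(N,L)$ acts on $\cQ(N,L)$, and acts trivially on $L_0$ and on $N_0/L$. It gets smaller when $N$ or $L$ does. For $l\in L$, $x\in N\cap l^\perp$ and $c\in\Z$ lifting $\mu(x)$, it contains the Eichler transformation
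\[ E_{l,x}(y)=y+\lambda(l,y)x-\epsilon\lambda(x,y)l-\epsilon c\lambda(l,y)l. \]

\begin{proposition}\label{prop:Q}
For a pair of rank $h\geq1$, the poset $\cQ(N,L)$ is $(h-2)$-acyclic. If $\operatorname{char}\kk\neq2$ then $\widetilde H_{h-1}(\cQ(N,L))_{\Gamma(N,L)}=0$.
\end{proposition}

\begin{proof}
We use induction on $\rk N+\rk L$. If $L_0=0$ and $N_0=L$, then $N$ is a greatest element of $\cQ(N,L)$. Otherwise we are in one of two cases.
\begin{enumerate}[(a)]
\item $L_0\neq0$. Fix a surjection $\phi_0\colon L_0\to\Z$, and let $\cA$ be the set of its extensions to $L$. Let $f(U)\subset\cA$ consist of those vanishing on $U\cap L$. For $F\subset\cA$ put $(N_F,L_F)=(N,\bigcap_{\phi\in F}\ker\phi)$.
\item $N_0\neq L$. Fix a surjection $\phi_0\colon N_0\to\Z$ vanishing on $L$, and let $\cA$ be the set of its extensions to $N$. Let $f(U)\subset\cA$ consist of those vanishing on $U$. Put $(N_F,L_F)=(\bigcap_{\phi\in F}\ker\phi,L)$.
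\end{enumerate}
In both cases $\cA$ is a torsor under $\Z^h$. Call an orbit of a summand of $\Z^h$ a \emph{flat}. Let $Y$ be the poset of flats under reverse inclusion. It has least element $\cA$, so is contractible. Each $f(U)$ is a flat. To see that it is non-empty, use $L=(L\cap U)\oplus(L\cap U^\perp)$ in case (a) and $N/L=U/(L\cap U)\oplus(N\cap U^\perp)/(L\cap U^\perp)$ in case (b); in each, $\phi_0$ is defined on a summand of the second term.

We obtain a $\Gamma(N,L)$-equivariant map $f\colon\cQ(N,L)\to Y$, with $f^{-1}(Y_{\leq F})=\cQ(N_F,L_F)$. Let $F$ have dimension $p$. Since $\phi_0$ is onto, the image of $\bigcap_{\phi\in F}\ker\phi$ in $L/L_0$, respectively $N/N_0$, is the full annihilator of $F-F$. So $(N_F,L_F)$ is a smaller pair of rank $h-p$, and its poset is $(h-p-2)$-acyclic, being empty when $p=h$. The poset $Y_{>F}\cong\cT(\{1\}\times\Z^p)^{op}$ is $(p-2)$-acyclic. Thus all links are $(h-2)$-acyclic, and Lemma \ref{lem:fibre} gives the first claim.

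For the second we check that the coinvariants of
\[ \widetilde H_{h-1}(\mathrm{Lk}(F))=\widetilde H_{h-p-1}(\cQ(N_F,L_F))\otimes\widetilde H_{p-1}(Y_{>F}) \]
vanish. For $p<h$ this follows by induction, as $\Gamma(N_F,L_F)$ fixes $F$ pointwise. For $p=h$ it follows from Lemma \ref{lem:steinberg}, once we know that $\Gamma(N,L)$ induces every affine automorphism of $\cA$.

Complete a basis of a complement of $L_0$ in $L$ to a hyperbolic basis of a genus $h$ submodule of $N$. The usual action of $\GL_h(\Z)$ on this submodule lies in $\Gamma(N,L)$ and gives all linear parts. Choose $z$ with $\phi_0(z)=1$. The translations are given by $E_{z,x}$, $x\in N$, in case (a), and by $E_{l,z}$, $l\in L$, in case (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hopf}(i)]
Let $Z(M)$ be the poset of pairs $(U,L)$, with $U\in\cP(M)$ and $L$ a Lagrangian of $U$, ordered by inclusion of both. For the map $Z(M)\to T$, the link of an $L$ of rank $r$ is $\cQ(M,L)*T(L^\perp/L)$. Its factors are $(r-2)$- and $(g-r-2)$-acyclic. By Lemmas \ref{lem:fibre} and \ref{lem:T}, $Z(M)$ is $(g-2)$-acyclic.

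Now let $g\geq2$, and let $Z_{<g}$ and $T_{<g}$ be the subposets where $\rk L<g$. For the map $Z_{<g}\to\cP_{<g}(M)$, the link of a $U$ of genus $r$ is $Z(U)*\cP_{<g-r}(U^\perp)$, which is $(g-3)$-acyclic. So $\widetilde H_{g-2}(Z_{<g})\to\St_g$ is onto. By \eqref{eq:delta} it suffices to show that its source has no $G_g$-coinvariants.

The links for $Z_{<g}\to T_{<g}$ are $\cQ(M,L)*T_{<g-r}(L^\perp/L)$. Here $T$ is obtained from $T_{<g}$ by coning off $\cT(L)$ for each Lagrangian $L$. So $T_{<g}$ is $(g-3)$-acyclic and $\widetilde H_{g-2}(T_{<g})$ is a quotient of $\bigoplus_L\widetilde H_{g-2}(\cT(L))$. In particular the links are $(g-3)$-acyclic, and we have an exact sequence
\[ H_{g-1}(T_{<g},Z_{<g})\longrightarrow\widetilde H_{g-2}(Z_{<g})\longrightarrow\widetilde H_{g-2}(T_{<g})\longrightarrow0. \]
The right-hand term has no coinvariants by Lemma \ref{lem:steinberg}, since the stabiliser of a Lagrangian $L$ maps onto $\GL(L)$. The left-hand term has none by Lemma \ref{lem:fibre} and Proposition \ref{prop:Q}, since $\Gamma(M,L)$ acts trivially on $L^\perp/L$.
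\end{proof}

\subsection{At the prime two}

Now let $\kk=\F_2$. Embed $\GL_g$ in $G_g$ in the usual way, and let $h\in H_1(G_2)$ be the class of an elementary matrix. This matrix is a commutator in $\GL_3$, so $\sigma h=0$.

Over $\F_2$, the six vectors of $\sH^2$ with $\mu=1$ are the non-zero vectors of two orthogonal planes,
\[ \langle e_1+f_1,\ e_1+e_2+f_2\rangle\quad\text{and}\quad\langle e_2+f_2,\ e_1+f_1+e_2\rangle. \]
Thus $\mathrm{O}_4^+(\F_2)=S_3\wr S_2$. The subgroup $G_1\times G_1$ preserves each plane. The elementary matrix exchanges them, and so does the swap of the two copies of $\sH$.

\begin{lemma}\label{lem:E8}
For $G_g=\mathrm{O}^+_{2g}(\F_2)$, the class $h^2$ is non-zero in $H_2(G_4,G_3)$, and $H_2(G_3,G_2)$ is one-dimensional.
\end{lemma}

\begin{proof}
We use standard facts about the lattice $E_8$ \cite{CS}. With $\mu(x)=|x|^2/2$ we have $E_8/2\cong\sH^4$, the pairs of roots correspond bijectively to the vectors with $\mu=1$, and the Weyl group is a central extension
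\[ 1\longrightarrow\{\pm1\}\longrightarrow W(E_8)\longrightarrow G_4\longrightarrow1. \]
Let $c\in H^2(G_4)$ be its class. The group $S_8$ of coordinate permutations fixes the classes of $(2,0,\dots,0)$ and $(\frac12,\dots,\frac12)$, which span a hyperbolic plane. So $S_8$ injects into $G_3$, and both have order $40320$. Hence $c$ vanishes on $G_3$.

The class $h^2$ is the torus spanned by two commuting elementary matrices, so $\langle c,h^2\rangle$ is the commutator of their lifts. These matrices permute four orthogonal anisotropic planes by $(12)$ and $(34)$. The lattice $E_8$ contains $A_2^4$ with index $9$, and we may take the four planes to be the reductions of the four copies of $A_2$. The lifts then permute these copies, and so act on $E_8/A_2^4\cong\F_3^2$. This group is the tetracode, whose four lines are the kernels of the four projections to $A_2^\vee/A_2$. The first lift is therefore a non-scalar map with eigenlines $3$ and $4$, and the second exchanges these lines. They do not commute, so $\langle c,h^2\rangle\neq0$. This proves the first claim.

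The $28$ transpositions of $S_8$ are the $28$ reflections in $G_3$. So $G_1\times G_1$ is generated by two disjoint transpositions. The basis $w_1^2,w_2$ of $H^2(S_8)$ restricts to the independent classes $(x+y)^2,xy$ on this subgroup. Hence $H_2(G_2)\to H_2(G_3)$ is onto. Finally, $H_1(G_2)\to H_1(G_3)$ is a surjection $\F_2^2\to\F_2$. This gives the second claim.
\end{proof}

By \eqref{eq:delta}, $\Delta_2$ is the cokernel of $H_1(G_1\times G_1)\to H_1(G_2)$. The product in $\Delta$ is the shuffle product, so $\bar\sigma^2$ is represented by $[\sH\oplus0]-[0\oplus\sH]\in\St_2$. In the cokernel this is the class of the swap.

The group $G_2$ is generated by $G_1\times G_1$ and $\GL_2$. Indeed, the subgroup they generate contains $E_{e_1,e_2}$ and $E_{e_1,f_2}$, and hence the stabilisers of $\langle e_1\rangle$ and $\langle e_1,e_2\rangle$. These stabilisers generate $G_2$, as it acts transitively on the edges of the connected graph $T(\sH^2)$. So $\Delta_2$ is spanned by the image $\bar h$ of $h$.

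\begin{proof}[Proof of Theorem \ref{thm:hopf}(ii)]
We treat the two form parameters and quadratic forms over $\F_2$ together. In all three cases $G_g$ maps to $\mathrm{O}^+_{2g}(\F_2)$. The action on the two planes shows that $\bar\sigma^2=\bar h\neq0$. Let $A$ be the dual Hopf algebra of $\Delta$, with generators $a\in A_1$ and $b\in A_2$. Then $a^2=0$, and the coproduct satisfies
\[ \psi(b)=b\otimes1+a\otimes a+1\otimes b. \]
It follows that $q=ab+ba$ is primitive.

Write $R=R^a$. The map $R\to\Omega\Delta$ of Proposition \ref{prop:compare} sends $\sigma$ to $h_0=[\bar\sigma]$ and $h$ to $h_1=[\bar h]$. Since $\sigma h=0$, some element of $\Delta_3$ has reduced coproduct $\bar\sigma\otimes\bar h$. It evaluates to $1$ on $q$, so $q\neq0$.

Let $N$ be the cofibre of $R\to\Omega\Delta$. As $G_0$ is trivial, its cells have positive weight, and degree greater than their weight. Proposition \ref{prop:compare} with $C=\sE$ and $j=2$ gives $H_{g,d}(R/\sigma)=0$ for $2d<g$. So \eqref{eq:cells} gives $H_{4,3}(N/\sigma)=H_{3,2}(N/\sigma)=0$. Therefore
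\begin{equation}\label{eq:low}
H_{g,d}(R/\sigma)\to H_{g,d}(\Omega\Delta/\sigma)\text{ is injective at $(4,2)$ and onto at $(3,2)$.}
\end{equation}
By Lemma \ref{lem:E8}, $h_1^2$ is then not divisible by $h_0$ in the commutative ring $\Ext_A(\F_2,\F_2)$.

Suppose that $b^2$ is not a scalar multiple of $aba$. Choose $z\in\Delta_4$ with $z(b^2)=1$ and $z(aba)=0$. Its reduced coproduct is $\bar h\otimes\bar h+\bar\sigma\otimes u+v\otimes\bar\sigma$, where $u(x)=z(ax)$ and $v(x)=z(xa)$. Both $u$ and $v$ vanish on $ab$ and $ba$, so are primitive. Then $h_1^2=h_0[u+v]$, a contradiction.

The component of $\psi(b^2)$ in $A_3\otimes A_1$ is $q\otimes a\neq0$. Hence $b^2\neq0$, and so $b^2=aba$. We obtain a map of Hopf algebras $A(1)\to A$. It is injective on primitives, and therefore injective. Its dual is the required surjection.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hopf}(iii)]
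Over $\Z$ and over $\F_2$, the group $\Sp_4$ is generated by conjugates of $\Sp_2$, so $\Delta_2=0$. Write $\Delta^O,A^O$ and $\Delta^S,A^S$ for the Hopf algebras of quadratic and of alternating forms over $\F_2$. We establish three facts about these.

\emph{The map $A^S\to A^O$ is injective.} Let $M$ be $\sH^g$ as an alternating form. Let $\widetilde M=\sH^g\oplus\langle z\rangle$ be the quadratic form in which $z$ is orthogonal to everything and $\mu(z)=1$. Projection gives a map $\cP_{<g}(\widetilde M)\to\cP_{<g}(M)$. The preimage $\widetilde U$ of a $U\in\cP_{<g}(M)$ of genus $r$ has Witt index $r$, since every vector has a lift with $\mu=0$. By Theorem \ref{thm:alg} the links $\cP(\widetilde U)*\cP_{<g-r}(U^\perp)$ are $(g-3)$-acyclic, so the map is onto on $\widetilde H_{g-2}$.

The $(g-2)$-acyclic poset $\cP(\widetilde M)$ is obtained from $\cP_{<g}(\widetilde M)$ by coning off the $\cP_{<g}(U')$ with $U'$ of genus $g$. So the homology of these subposets generates $\widetilde H_{g-2}(\cP_{<g}(\widetilde M))$. Each projection $\sH^g\cong U'\to M$ differs from the standard one by an element of $\Sp_{2g}(\F_2)$. Thus $\Delta^O_g\to\Delta^S_g$ is onto.

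\emph{We have $A^S_3\neq0$.} Otherwise Proposition \ref{prop:compare} with $C=\sE$ and $j=4$ would give $H_2(\Sp_6(\F_2),\Sp_4(\F_2))=0$. This is false, as $\Sp_4(\F_2)\cong S_6$ has non-zero $H_1$ while $\Sp_6(\F_2)$ is perfect.

\emph{The only non-zero primitive in $A^O_3$ is $q$.} By Lemma \ref{lem:E8} and \eqref{eq:low}, the space $H_{3,2}(\Omega\Delta^O/\sigma)$ has dimension at most one. As $h_0h_1=0$, its dimension is $1+\dim\Ext^{1,3}_{A^O}$. So $A^O_3$ has no indecomposables. It is spanned by $ab$ and $ba$, and $ab$ is not primitive.

Now take a non-zero $t\in A^S_3$. It is primitive because $A^S_2=0$, so it maps to $q$. By injectivity, $a$ and $t$ generate a copy of $E(1)$ in $A^S$. Map this to the dual Hopf algebra for $(-1,\Z)$. The image of $t$ is non-zero, because its further image in the dual Hopf algebra for $(-1,2\Z)$ can be computed through $A^O$, and is $q\neq0$. So $E(1)$ injects, and we dualise.
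\end{proof}

\section{Topology}

Fix $n\geq3$. We use the form parameter $(1,0)$ if $n$ is even, $(-1,\Z)$ if $n=3,7$, and $(-1,2\Z)$ otherwise. In this section $H_n$ of a manifold has integer coefficients.

A \emph{based manifold} is a smooth $2n$-manifold, not necessarily compact, with a point $*$ in its boundary. By a \emph{handlebody} $V$ we mean a parallelisable manifold obtained from a half-ball by attaching $n$-handles to the round part of its boundary. It is based at the centre of the flat face. We write $\partial_1V$ for the closure of the complement of the flat face in $\partial V$, and $V^\circ=V\setminus\partial_1V$.

Intersection numbers and normal bundles of embedded spheres make $H_n(V)$ a free quadratic module. By Wall \cite{Wal62,Wal63}, this module determines $V$ up to diffeomorphism, and every basis of it comes from a handle decomposition. Also, a compact parallelisable $(n-1)$-connected $2n$-manifold with simply-connected boundary is a handlebody \cite{Sma}.

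\begin{definition}
A \emph{piece of genus $r\geq1$} in a based manifold $X$ is an open neighbourhood of $*$ which is diffeomorphic, as a based manifold, to $K^\circ$ for a handlebody $K$ with $H_n(K)\cong\sH^r$. For a subgroup $N\subset H_n(X)$, let $\cP(X,N)$ be the discrete poset of those pieces $O$ for which $H_n(O)$ maps into $N$, ordered by inclusion. Put $\cP(X)=\cP(X,H_n(X))$.
\end{definition}

For $X=V^\circ$, taking homology gives a surjection $\cP(V^\circ,N)\to\cP(N)$. The main result of this section is the following.

\begin{theorem}\label{thm:top}
Let $X$ be a simply-connected based manifold. If $\cP(X,N)$ contains a piece of genus at least $g$, then it is $(g-2)$-acyclic.
\end{theorem}

Any cycle is supported on a finite subposet $\cF\subset\cP(X,N)$. Working upwards through $\cF$, we can shrink each $O\in\cF$ along a collar to a compact handlebody $K_O\subset O$, so that $K_O\subset K_{O'}^\circ$ whenever $O<O'$. The map $O\mapsto K_O^\circ$ is homotopic to the inclusion of $\cF$; we call it a \emph{shrinking}. Each $\partial_1K_O$ is a separating $(2n-1)$-disc, which we call a \emph{wall}.

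The next lemma covers the poset by complements of discs, in the spirit of the use of arcs in \cite{E2,Sie}. Our discs are allowed to intersect.

\begin{lemma}\label{lem:fibres}
Suppose that Theorem \ref{thm:top} holds for all $g\leq j$. Let $V$ be a handlebody and let $U\subset H_n(V)$ be hyperbolic of genus $r\geq1$. Then $\cP(V^\circ,U)$ is $(\min(r,j)-1)$-acyclic.
\end{lemma}

\begin{proof}
The poset is non-empty. Put $m=\min(r,j)-1$ and use induction on the rank of $H_n(V)$. If $U=H_n(V)$ then $V^\circ$ is a greatest element. Otherwise fix a surjection $\phi\colon H_n(V)\to\Z$ which vanishes on $U$.

Take a shrinking of a non-empty finite subposet $\cF$. Each $V\setminus K_O^\circ$ is a handlebody, and $\phi$ is onto on its homology. Choose a handle decomposition of it in which $\phi$ is a dual basis vector. The corresponding cocore is a disc $D_O\subset V\setminus K_O$, whose boundary we may move into $\partial_1V$. Intersection with $D_O$ is $\phi$, and $V^\circ\setminus D_O\cong (V')^\circ$ for a handlebody $V'$ with $H_n(V')=\ker\phi$. After small isotopies the discs $D_O$ are in general position.

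The shrinking lands in the union of the posets $\cP(V^\circ\setminus D_O,U)$, each of which is $m$-acyclic by induction. An intersection of several of them is $\cP(X',N')$, where $X'$ is the complement of several discs and $N'$ is the preimage of $U$. The discs have codimension at least three, so $X'$ is simply-connected.

Choose a piece of $V^\circ$ with homology $U$. Its core spheres have algebraic intersection zero with every disc. The Whitney trick moves them off all the discs, with Whitney discs chosen to avoid the other spheres and discs. So $\cP(X',N')$ contains a piece of genus $r$, and is $(m-1)$-acyclic by hypothesis. By Lemma \ref{lem:nerve} the union is $m$-acyclic. Thus every reduced cycle of degree $\leq m$ on $\cF$ bounds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:top}]
We use induction on $g$, the cases $g\leq1$ being trivial.

\emph{Step 1: $X=V^\circ$ for a handlebody $V$.} For the map $\cP(X,N)\to\cP(N)$, the link of a $U$ of genus $r$ is $\cP(X,U)*\cP(N\cap U^\perp)$. If $r\geq g$, the first factor is $(g-2)$-acyclic by Lemma \ref{lem:fibres}. If $r<g$, it is $(r-1)$-acyclic, and the second factor is $(g-r-2)$-acyclic by Lemma \ref{lem:witt} and Theorem \ref{thm:alg}. So all links are $(g-2)$-acyclic. As $\cP(N)$ is too, Lemma \ref{lem:fibre} finishes this case.

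\emph{Step 2: an auxiliary complex.} Now let $X$ be arbitrary. Take a shrinking of a finite subposet $\cF$, and a half-ball $B$ about $*$ inside every $K_O^\circ$. Let $x_1,\dots,x_{2g}\in\pi_n(X)=\pi_n(X,B)$ be the classes of the core spheres of a genus $g$ piece in $\cP(X,N)$.

A \emph{system} is a tuple of disjoint neat embeddings
\[ d_1,\dots,d_{2g}\colon(D^n,\partial D^n)\longrightarrow(X\setminus B^\circ,\partial_1B) \]
which avoid $\partial X$ and represent the $x_i$. It is \emph{adapted} to $O\in\cF$ if each $d_i$ is transverse to $\partial_1K_O$ and $d_i^{-1}(K_O)$ is a collar of $\partial D^n$. For a possibly empty chain $c$ in $\cF$, let $J_c$ be the following simplicial complex. Its vertices are the systems adapted to all members of $c$, and its simplices are the finite sets of pairwise disjoint such systems.

We claim that $J_c$ is contractible. Given a finite subcomplex, replace each vertex by a generic nearby parallel copy. This changes the inclusion to a contiguous map. So it suffices to find a vertex disjoint from finitely many given vertices in general position.

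The walls of $c$ cut $X\setminus B^\circ$ into simply-connected regions. Each has an inner wall, counting $\partial_1B$ as a wall. The space $X$ is equivalent to the wedge of the regions, and all but the outermost are $(n-1)$-connected. So $\pi_n(X)$ is the sum of their $n$th homotopy groups. We may therefore represent each $x_i$ by a generically immersed disc which meets the outermost region in a disc and each other region in an annulus. Call the parts of old or new discs in a region \emph{sheets}. Every sheet is connected and reaches the inner wall.

Work inwards from the outermost region, and consider a double point involving a new sheet. Join it to the inner wall by an arc in each branch, and join the two endpoints by an arc in the wall. The resulting triangle bounds a $2$-disc in the region. Since $n\geq3$, we may take this disc to be embedded and otherwise disjoint from all sheets. There is no framing obstruction, because no condition is imposed along the side in the wall. Pushing the new sheet across the disc removes the double point. It changes the inner boundary of the sheet by a homotopy in the wall, whose track we add to the sheet in the next region. At $\partial_1B$ the boundary is free to move. After treating all regions we have the required vertex, which proves the claim.

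Let $J=\bigcup_cc*J_c$. It contains $\cF$. It is built from $J_\emptyset$ by attaching the $c*J_c$ along $\partial c*J_c$, in order of increasing $c$. These complexes are all contractible, so $J$ is contractible.

\emph{Step 3: acyclic carriers.} For a simplex $\rho=c*\tau$ of $J$, let $Z_\rho\subset X$ be the union of $B$, the $K_O$ for $O\in c$, and the discs of $\tau$. By adaptedness, $Z_\rho$ is obtained from the largest of these $K_O$, or from $B$ if $c$ is empty, by attaching disjoint $n$-discs. The bundle $TX$ is trivial on $K_O$ and on each $x_i$. So $Z_\rho$ has arbitrarily small regular neighbourhoods $V_\rho^\circ$, with $V_\rho$ a handlebody whose homology maps into $N$. In particular $\cP(V_\rho^\circ)\subset\cP(X,N)$.

This subposet is $(g-2)$-acyclic. If $\tau$ is empty, then $V_\rho^\circ$ is a piece, and so a greatest element. Otherwise $V_\rho$ contains embedded spheres representing the $x_i$. Homotopic embedded $n$-spheres in a simply-connected $2n$-manifold are regularly homotopic, since the regular homotopy classes in a homotopy class are distinguished by the self-intersection number (cf.\ \cite[\S5]{Wal70}). So these spheres have the same normal bundles and intersection numbers as the cores of the original piece. Hence $g(H_n(V_\rho))\geq g$, and Step 1 applies.

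A reduced cycle of degree $\leq g-2$ on $\cF$ bounds in some finite subcomplex $J'\subset J$ containing $\cF$. Choose the $V_\rho^\circ$ for $\rho\subset J'$ in order of decreasing dimension, so that faces get smaller neighbourhoods. Then $\rho\mapsto\cP(V_\rho^\circ)$ is a $(g-2)$-acyclic carrier, and it carries the shrinking. The chain map induced by the shrinking therefore extends over the $(g-1)$-skeleton of $J'$. So the cycle bounds in $\cP(X,N)$.
\end{proof}

\begin{corollary}\label{cor:St}
Let $K$ be a handlebody with $H_n(K)=\sH^g$, and let $\cP_{<g}(K^\circ)$ be the poset of its pieces of genus less than $g$. Then $\cP_{<g}(K^\circ)\to\cP_{<g}(\sH^g)$ is an isomorphism on reduced homology in degrees $\leq g-2$.
\end{corollary}

\begin{proof}
The link of a $U$ of genus $r$ is $\cP(K^\circ,U)*\cP_{<g-r}(U^\perp)$. Lemma \ref{lem:fibres} now holds for all $j$, so the factors are $(r-1)$- and $(g-r-3)$-acyclic. The link is thus $(g-2)$-acyclic, and Lemma \ref{lem:fibre} applies.
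\end{proof}

\section{Resolutions of moduli spaces}

Model $\cR=\coprod_{g\geq0}\MM(W_{g,1})$ by submanifolds of $I^{2n}\times\mathbb{R}^\infty$ which are standard near the boundary and diffeomorphic to $W_{g,1}$ relative to it. This is an $E_{2n}$-algebra. Allowing the first side of the cube to have any length gives an equivalent topological monoid. We write $K(r)$ for the manifold given by a point $r\in\cR$. Taking $H_n$ is a symmetric monoidal functor on the fundamental groupoid, so gives an $E_2$-map $\cR\to\cR^a$. This is onto on fundamental groups \cite{Kre}.

Let $P=\partial W$, and choose a cube $I^{2n-1}\subset P$ in the component used for stabilising. Let $\cN=\coprod_T\MM(T)$, where $T$ runs over the compact simply-connected manifolds with boundary $P$, up to diffeomorphism relative to $P$. We use the submanifold model of \cite[\S6]{GRW}. Implanting $K(r)$ in a cylinder on $P$ and gluing on the resulting cobordism makes $\cN$ a left $\cR$-module (cf.\ \cite{Kra}). Let $T^\circ$ be the union of the interior of $T$ and an open disc in $P$ containing the cube, based at the centre of the cube.

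We grade $\cN$ by genus. To see that the action respects this, recall from \cite[\S5]{GRW} the quadratic module $\mathsf{I}^{\mathrm{fr}}_n(T)$ of framed immersed spheres. By the Whitney trick its Witt index is $g(T)$, and connected sum with $W_1$ adds a copy of $\sH$. So $g(T\#W_1)=g(T)+1$ by Lemma \ref{lem:witt}.

\begin{lemma}\label{lem:bar}
The homotopy fibre of $B(\cR_{>0},\cR,\cN)\to\cN$ over $T$ is weakly equivalent to $\cP(T^\circ)$. The homotopy fibre of $B(\cR_{>0},\cR,\cR_{>0})\to\cR_{>0}$ over $W_{g,1}$ is weakly equivalent to $\cP_{<g}(W_{g,1}^\circ)$. These equivalences are natural for diffeomorphisms.
\end{lemma}

\begin{proof}
First note that if $T'\#W_r$ belongs to $\cN$ then so does $T'$. The same is true of $\cR$. Indeed, if $T'\#W_r\cong W_{g,1}$ relative to the boundary, then $T'$ is a handlebody with form $\sH^{g-r}$. So $T'\cong W_{g-r,1}\#\Sigma$ relative to the boundary, for a homotopy sphere $\Sigma$ with $W_g\#\Sigma\cong W_g$. The inertia group of $W_g$ is trivial \cite{Kos}, so $\Sigma$ is standard.

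For an open neighbourhood $X$ of $*$ in $T^\circ$, let $F_p(X)$ be the space of tuples $(r_0,\dots,r_p,e)$. Here $r_0\in\cR_{>0}$, the other $r_i$ lie in $\cR$, and $e\colon K(r_0\cdots r_p)\to X$ is an embedding. We require $e$ to meet $\partial X$ neatly in the outer face, and to be standard to first order at the centre of that face. These form a semisimplicial space: the face maps multiply adjacent $r_i$, except for the last, which forgets $r_p$ and restricts $e$.

By isotopy extension, the homotopy fibre over $T$ of gluing on a cobordism is the space of embeddings of that cobordism in $T$ which fix $P$ (cf.\ \cite[\S6]{GRW}). All such embeddings occur, by the first paragraph. Restricting them to $K(r)$ is a weak equivalence, by uniqueness of collars and of discs. So the first homotopy fibre is $|F_\bullet(T^\circ)|$. The same applies with $\cR$ in place of $\cN$. Since $B(\cR_{>0},\cR,\cR)\simeq\cR_{>0}$, it follows that $|F_\bullet(O)|$ is weakly contractible for every piece $O$.

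The subsets $F_p(O)\subset F_p(T^\circ)$ are open. The pieces containing the image of a given $e$ form a neighbourhood basis of that image, so their poset is cofiltered and hence contractible. By \cite[Theorem A.3.1]{Lur}, a space is the homotopy colimit of any diagram of open subsets in which those containing each given point form a contractible poset. Realising in $p$, we obtain natural weak equivalences
\[ \cP(T^\circ)\longleftarrow\operatorname*{hocolim}_{O\in\cP(T^\circ)}|F_\bullet(O)|\longrightarrow|F_\bullet(T^\circ)|. \]
For the second fibre, use only tuples and pieces of total genus less than $g$.
\end{proof}

Let $R$ and $\mathbf N$ be the chains on $\cR$ and $\cN$, weighted by genus. Then $H_{*,0}(R)=\kk[\sigma]$, and $\sigma$ acts by the stabilisation map.

\begin{proposition}\label{prop:final}
The algebra $R$ is standard, and $\Delta(R)\to\Delta(R^a)$ is an isomorphism. Moreover $H_{g,d}(\kk\otimes_R\mathbf N)=0$ for $d<g$, and this also holds with $\Z$ in place of $\kk$.
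\end{proposition}

\begin{proof}
Let $R_0=R/R_{>0}=C_*(\MM(D^{2n}))$. As $H_0(R_0)=\kk$, tensoring with $\kk$ over $R_0$ preserves connectivity and the lowest homology group in each weight.

The complex $R_0\otimes_R\mathbf N$ is the cone of $R_{>0}\otimes_R\mathbf N\to\mathbf N$. In weight $g$ this is the map on chains of a map whose homotopy fibres are $(g-2)$-acyclic, by Lemma \ref{lem:bar} and Theorem \ref{thm:top}. So the cone has no homology in degrees $d<g$, over $\kk$ or over $\Z$.

In positive weight, $R_0\otimes_RR_0$ is the suspension of the cone of $R_{>0}\otimes_RR_{>0}\to R_{>0}$. By Lemma \ref{lem:bar}, Corollary \ref{cor:St} and the Serre spectral sequence, its homology in weight $g$ vanishes in degrees $d<g$. In degree $g$ it is the coinvariants of $\St_g$ under $\pi_1\MM(W_{g,1})$, which maps onto $G_g$. The map $\cR\to\cR^a$ induces $O\mapsto H_n(O)$ on homotopy fibres, so it induces the resulting isomorphism with \eqref{eq:delta}.
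\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main}, \ref{thm:sharp} and \ref{thm:groups}]
By Proposition \ref{prop:final} and Theorem \ref{thm:hopf} we may apply Proposition \ref{prop:compare} to $R$ with the data below. The constants $c$ are read off from \eqref{eq:table}.
\[
\begin{array}{l|c|c|c|l}
 & C & j & c & H_{g,d}(R/\sigma)=0\text{ for}\\ \hline
\operatorname{char}\kk\neq2 & \sE & \infty & 0 & d<g\\
\kk=\F_2,\ n=3,7 & E(1)_* & 3 & 0 & 3d<2g\\
\kk=\F_2,\ n\neq3,7 & A(1)_* & 3 & -2/3 & 3d<2g-2
\end{array}
\]
The integral homology groups of $\MM(W_{g,1})$ are finitely generated \cite{Kup}. So the first range holds over $\Z[\frac12]$, and the other two hold over $\Z$.

By Proposition \ref{prop:final} and \eqref{eq:cells}, the groups $H_{g,d}(\mathbf N/\sigma)=H_d(\cN_g,\cN_{g-1})$ vanish in the same ranges. Replacing $g$ by $g+1$ gives the epimorphism ranges of Theorem \ref{thm:main} for $\cN_g\to\cN_{g+1}$. If the range in question includes degree $1$, this map is bijective on components, so the vanishing holds for $\MM(W)\to\MM(W\#W_1)$. If it does not, there is nothing to prove. This establishes Theorem \ref{thm:main}.

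Every bidegree in \eqref{eq:table} has $3d\leq2g$, and so satisfies $\ell<c+1$. By the surjectivity in Proposition \ref{prop:compare}(ii), the group $H_d(\MM(W_{g,1}),\MM(W_{g-1,1});\F_2)$ is non-zero at each bidegree of positive weight listed for the relevant $C$. These are the pairs $(g+1,k)$ of Theorem \ref{thm:sharp}. In each case the integral relative homology vanishes in all lower degrees, so the integral group is non-zero as well.

Theorem \ref{thm:groups} follows by applying the same table and the same surjectivity to $R^a$.
\end{proof}

\end{document}
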